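\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ohi}{O(h^{\infty})}
\newcommand{\wh}{\widehat}

\title[Semiclassical Measures of Resonant States]
{Semiclassical Measures of Chaotic Resonant States Have Full Support}
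\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider resonant states of two-dimensional chaotic scattering systems, with
resonances in a fixed strip. Their semiclassical measures are known to be
supported in the outgoing tail of the trapped set. We prove that the support is
always the entire outgoing tail. We also prove a power bound on the mass of small
balls. The results apply to convex obstacles, potentials, negatively curved
surfaces with funnels, and open quantum maps, where they rule out atoms. In
particular, a resonant state on a convex co-compact hyperbolic surface is
controlled by its mass on any nonempty open set, uniformly in the frequency.
\end{abstract}
\maketitle

\section{Introduction}

The phase space distribution of a sequence of high-frequency eigenfunctions is
recorded by a \emph{semiclassical measure}, and a basic problem of quantum chaos
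is to decide which measures occur. On a closed surface of negative curvature,
every semiclassical measure has full support in the cosphere bundle. This was
proved by Dyatlov and Jin \cite{DJ} in constant curvature, and by Dyatlov, Jin,
and Nonnenmacher \cite{DJN} in general.

In a scattering system, eigenfunctions are replaced by \emph{resonant states},
see the book by Dyatlov and Zworski \cite{DZ}. Casati, Maspero, and Shepelyansky
\cite{CMS} observed numerically that in the chaotic case these states spread over
a fractal set. That set is the \emph{outgoing tail} $\Gamma_+$, which consists of
the trajectories trapped in the past. Keating--Novaes--Prado--Sieber \cite{KNPS}
and Nonnenmacher--Rubin \cite{NR} for open quantum maps, and
Nonnenmacher--Zworski \cite{NZ} for Schr\"odinger operators, showed that the
semiclassical measures are supported in $\Gamma_+$, and that the classical
dynamics multiplies them by a constant determined by the decay rate.

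These two conditions leave a great deal of freedom. For every decay rate, they are
satisfied by an exponentially weighted measure on any single trajectory that
emerges from the trapped set. Nonnenmacher and Rubin posed the problem of
determining which of the classically allowed measures are semiclassical measures.
There are results for the Walsh model of the baker's map \cite{NR,KNNS}, which is
exactly solvable but is not a Fourier integral operator. For realistic systems,
Ketzmerick, Lorenz, and Schmidt \cite{KLS} give a conjectural answer supported by
numerics. To our knowledge it was not known, for the three-disc scatterer or for
a general convex co-compact surface, whether the support can be smaller than
$\Gamma_+$.

In this paper we settle the question of the support in dimension two: it is always
all of $\Gamma_+$, however large the fixed decay rate. We also show that the
measure cannot be too concentrated along the unstable direction. For open quantum
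maps, this excludes the pure point measures of \cite{NR}, even as components. We
do not classify the semiclassical measures, and our constants are not effective.

The argument of \cite{DJ,DJN} does not carry over. It applies the fractal
uncertainty principle of Bourgain and Dyatlov \cite{BD} to the set of points that
avoid a given open set for a long time. In an open system that set is not porous,
because it contains open sets of points which simply escape. We shall instead
follow the outgoing flux back to the Planck scale, and apply a uniqueness theorem
of Beurling there.

\subsection{The Classical Horseshoe}\label{ss:horseshoe}

Let $\kappa$ be a smooth symplectomorphism between open subsets of $\R^2$. By a
\emph{horseshoe} we mean a compact invariant set $K$ which is hyperbolic, locally
maximal, topologically transitive, and totally disconnected. A single periodic
orbit is allowed. We write $\dim K=2\delta$, so that $0\le\delta<1$. We denote by
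$\Gamma_+$ and $\Gamma_-$ the unions of the local unstable and stable manifolds.

We use the following standard description, which comes from a Markov partition and
the $C^{1+\beta}$ extension of the stable and unstable laminations (see Chapter 4
and Appendices 1 and 2 of Palis--Takens \cite{PT}). The set $K$ is covered by
finitely many disjoint open sets with $C^{1+\beta}$ coordinates
$(s_-,s_+)\in I_i^-\times I_i^+$. For each sign, the intervals $I_i^\pm$ have
disjoint closures. The indices are the vertices of a strongly connected directed
graph. For each edge $i\to j$ there are $C^{1+\beta}$ embeddings
$f_{ij}:I_j^-\to I_i^-$ and $g_{ij}:I_i^+\to I_j^+$, with derivatives at most
$\lambda^{-1}<1$ in modulus, such that
\[
\kappa(f_{ij}(s),s')=(s,g_{ij}(s')).
\]
The images of the $f_{ij}$ have disjoint compact closures in $\bigcup I_i^-$, and
likewise for the $g_{ij}$. If $C_-$ and $C_+$ are the attractors of these two
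families of contractions, then $\Gamma_\pm=\{s_\pm\in C_\pm\}$ and
$K=\Gamma_+\cap\Gamma_-$.

Put $d_\pm=\dist(s_\pm,C_\pm)$. Near $K$ we have $\dist(\cdot,K)\asymp d_++d_-$ and
\begin{equation}\label{expand}
\lambda d_-\le d_-\circ\kappa\le Cd_-,\qquad d_+\circ\kappa\le\lambda^{-1}d_+.
\end{equation}
A \emph{branch} is a composition $\Phi$ of the $f_{ij}$ along a path in the graph.
By bounded distortion, $|\Phi'|$ is constant up to a uniformly bounded factor, and
for $s$ near $C_-$,
\begin{equation}\label{distortion}
\dist(\Phi(s),C_-)\asymp|\Phi'|\dist(s,C_-).
\end{equation}

Fix $\nu>0$. We call a closed set $Y\subset\R$ \emph{thin} if every open interval
$I$ of finite length has the following two properties.
\begin{itemize}
\item $I\setminus Y$ contains an open interval of length $\nu|I|$.
\item For $0<\ell\le|I|$, the set $I\cap Y$ can be covered by
$\nu^{-1}(|I|/\ell)^\delta$ closed intervals of length $\ell$.
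\end{itemize}
The class of thin sets is invariant under affine maps and closed under local
Hausdorff limits. Bounded distortion shows that $C_\pm$ are thin once $\nu$ is
small enough, and we fix such a $\nu$.

The next elementary proposition says that any hole reappears at every place and
every scale.

\begin{prop}\label{holes}
Let $J$ be a compact interval of positive length, close to $C_-$ and disjoint from
it. There is an $L$ such that, for all $y\in C_-$ and all small $r>0$, some branch
$\Phi$ satisfies
\[
\Phi(J)\subset[y-Lr,y+Lr],\qquad |\Phi(J)|\ge r/L,\qquad
r/L\le\dist(\cdot,C_-)\le Lr\ \text{ on }\Phi(J).
\]
\end{prop}
\begin{proof}
Choose a branch with derivative $\asymp r$ whose image contains $y$. Since the graph
is strongly connected, we may prolong its path by boundedly many edges so that its
domain contains $J$. The claims follow from bounded distortion and
\eqref{distortion}.
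\end{proof}

\subsection{Overview of Theorems and Proofs}

Our basic result is local near $K$. Let $M=M(h)$ be a compactly microlocalized
Fourier integral operator of order zero on $L^2(\R)$, associated with $\kappa$.
Let $a$ be the squared modulus of its principal symbol, regarded as a function of
the initial point. It may depend on $h$, and is bounded in $C^\infty$. We consider
families $u=u(h)$, defined along a sequence $h\to0$, such that $\|u\|_{L^2}\le1$
and
\begin{equation}\label{hyp}
a\ge1,\qquad \WF_h(Mu-u)=\emptyset,\qquad \WF_h(u)\subset\Gamma_+
\qquad\text{in a neighborhood of }K.
\end{equation}
The model case is $M=z^{-1}M_0$, where $M_0$ is an open quantum map that is
microlocally unitary near $K$, and $M_0u=zu$ with $0<c\le|z|\le1$.

\begin{thm}\label{mainR}
Let $K$ be a horseshoe, let $u$ satisfy \eqref{hyp}, and let $\mu$ be a
semiclassical measure of $u$. Then $K$ has a neighborhood $\U$ with the following
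properties.
\begin{enumerate}
\item Either $\mu(\U\setminus K)=0$, or $\U\cap\supp\mu=\U\cap\Gamma_+$.
\item For $\rho$ in a compact subset of $\U\setminus K$ and all $\eta>0$, we have
$\mu(B(\rho,\eta))\le C\eta^{1-\delta}$.
\end{enumerate}
\end{thm}

We next state the result for open cat maps. Let $S\in\mathrm{SL}(2,\Z)$ be
hyperbolic and let $\chi\in C^\infty(\T^2;[0,1])$. The quantizations $\wh S_N$ and
$\Op_N\chi$, for even $N$, are recalled in Section \ref{s:torus}.

\begin{thm}\label{mainT}
Suppose that $K=\bigcap_{n\in\Z}S^n(\supp\chi)$ is a horseshoe and that $\chi=1$
near $K$. Let $\mu$ be a semiclassical measure of normalized eigenvectors of
$(\Op_N\chi)\wh S_N$ whose eigenvalues have moduli converging to a limit in
$(0,1)$. Then $\mu$ has no atoms, and its support is the closure of
\[
\{\rho\in\T^2:\ \chi(S^{-n}\rho)>0\text{ for all }n\ge0\}.
\]
\end{thm}

For scattering, we consider $P=-h^2\Delta+V$ on a surface $X$ at an energy $E>0$,
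in one of three settings.
\begin{enumerate}
\item[(a)] $X$ is the exterior of two or more disjoint, smooth, compact convex
obstacles in $\R^2$ with positive boundary curvature. No obstacle meets the convex
hull of two others. We take $V=0$ and Dirichlet conditions.
\item[(b)] $X$ is a complete connected surface of negative curvature with
nonabelian fundamental group. Outside a compact set it consists of one or more
hyperbolic funnels. We take $V=0$.
\item[(c)] $X=\R^2$, $V\in C_0^\infty(\R^2;\R)$, and $E$ is a regular value of
$|\xi|^2+V$. The trapped set at energy $E$ is hyperbolic, transitive, and
topologically one-dimensional.
\end{enumerate}
The conditions on the trapped set in (c) hold automatically in (a) and (b). In
these settings $K$ denotes the trapped set of the flow at energy $E$, and
$\dim K=2\delta+1$. The set $\Gamma_+$ consists of the points of energy $E$ whose
backward trajectory is bounded. We write $\pi$ for the projection to $X$, and fix a
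sufficiently large compact set $X_0\subset X$.

\begin{thm}\label{mainX}
Fix $C_0>0$, and consider resonant states $u$ of $P$ with resonances $z$ satisfying
$|z-E|\le C_0h$, normalized by $\|u\|_{L^2(X_0)}=1$.
\begin{enumerate}
\item Every semiclassical measure $\mu$ of such states has $\supp\mu=\Gamma_+$.
\item For $\rho\in\Gamma_+\setminus K$ and small $\eta$, we have
$\mu(B(\rho,\eta))\le C_\rho\eta^{2-\delta}$. In case \textup{(a)} we assume here
that $\rho$ is an interior point whose backward trajectory is nowhere tangent to an
obstacle.
\item If $\Omega\subset X$ is open and meets $\pi(\Gamma_+)$, then there are
$C,h_0>0$ such that all such states with $h<h_0$ satisfy
\[
\|u\|_{L^2(X_0)}\le C\|u\|_{L^2(\Omega)}.
\]
In case \textup{(b)} this applies to every nonempty open set $\Omega$.
\end{enumerate}
\end{thm}

In cases (a) and (b) we may take $E=1$ and let $h^{-1}$ be the real part of the
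resonant frequency. Theorem \ref{mainX} then covers all high-frequency resonances
in any fixed strip. The condition on $\Omega$ is essentially sharp, since $u=\Ohi$
on compact subsets of the interior of $X$ that miss $\pi(\Gamma_+)$.

We give an overview of the proof of Theorem \ref{mainR}. Mass at distance $r$ from
$\Gamma_-$ leaves the neighborhood of $K$ after a time of order $\log(1/r)$. If we
weight it by the product of $a$ along its orbit, we obtain a conserved flux. We show
that this conservation law holds down to $r=R\sqrt h$, with a relative error
$O(1/R)$. A hole in $\supp\mu$ therefore produces an almost empty strip next to
every point of $K$, at the scale $R\sqrt h$.

We then rescale by $\sqrt h$ around a point of $K$ and let $h\to0$ with $R$ fixed.
The limit of $u$ is a tempered distribution. Iterating the equation $Mu=u$ shows
that its Fourier transform is supported in a thin set. Beurling's gap theorem
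prevents such a distribution from being almost zero on a strip unless it is small
nearby, and so the whole flux must vanish. Since the geometry is linearized at one
point at a time, we never need to quantize the coordinates $s_\pm$.

Several ingredients have precedents. The escape function and the two scales
$\sqrt h\ll R\sqrt h$ are those of Sj\"ostrand--Zworski \cite{SZ} and
Nonnenmacher--Sj\"ostrand--Zworski \cite{NSZ2}. We impose the weights on a wave
packet transform, as do Faure and Tsujii \cite{FT}. Proposition \ref{UC} is a
one-interval relative of the unique continuation estimate behind the fractal
uncertainty principle of \cite{BD}; see also Jaye--Mitkovski \cite{JM}.

Theorem \ref{mainR} is proved in Section \ref{s:line}. Theorems \ref{mainT} and
\ref{mainX} are reduced to it in Sections \ref{s:torus} and \ref{s:surfaces}.

\section{Open Quantum Maps on the Real Line}\label{s:line}

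\subsection{Review of Coherent States and Fourier Integral Operators}

We refer to Zworski \cite{Zworski} and Combescure--Robert \cite{CR} for the material
in this subsection. Put $\eps=\sqrt h$. For $\rho=(x,\xi)$ define the unitary operator
\[
W_\rho\phi(y)=\eps^{-1/2}e^{i\xi(y-x/2)/h}\phi\big((y-x)/\eps\big),
\]
and write $\tau_\zeta$ for $W_\zeta$ with $h=1$. Let $g_0(y)=\pi^{-1/4}e^{-y^2/2}$.
The transform
\[
T_hu(\rho)=(2\pi h)^{-1/2}\la u,W_\rho g_0\ra
\]
is an isometry from $L^2(\R)$ into $L^2(\R^2)$. The \emph{Husimi measure} of $u$ is
$dm=|T_hu|^2d\rho$, and the semiclassical measures of $u$ are its weak limits. A
point lies outside $\WF_h(u)$ if $T_hu=\Ohi$ near it. In the variable $\zeta$
defined by $\rho=q+\eps\zeta$, we have
\begin{equation}\label{rescale}
dm=|T_1(W_q^*u)(\zeta)|^2\,d\zeta.
\end{equation}

For a linear symplectic map $S$, let $\wh S$ be a metaplectic operator quantizing
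it. The propagation of coherent states, a consequence of stationary phase, says that
\begin{equation}\label{propagation}
W_{\kappa(\rho)}^*MW_\rho=c(\rho)\,\wh{d\kappa(\rho)}+\eps E_\rho,\qquad
|c(\rho)|^2=a(\rho).
\end{equation}
Here $E_\rho$ and $E_\rho^*$ are bounded on $\Sc(\R)$, uniformly in $h$ and locally
uniformly in $\rho$. Put $\bM=T_hMT_h^*$. It follows that there is a fixed rapidly
decreasing function $k$ for which the integral kernels satisfy
\begin{equation}\label{kernels}
\begin{split}
|\bM(\rho',\rho)|&\le h^{-1}k\big((\rho'-\kappa(\rho))/\eps\big),\\
|(\bM^*\bM-aT_hT_h^*)(\rho',\rho)|&\le \eps h^{-1}k\big((\rho'-\rho)/\eps\big)
\end{split}
\end{equation}
for $\rho$ in a fixed compact neighborhood of the microsupport of $M$. The remaining
$\rho$ contribute an operator of norm $\Ohi$.

\subsection{Preliminary Inequalities}\label{ss:prelim}

This subsection concerns distributions $G\in\Sc'(\R)$ whose \emph{spectrum}
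$\supp\wh G$ lies in a thin set. All constants are uniform over thin sets.

We use the following form of Beurling's gap theorem \cite[\S VII.A.2]{Koosis}.
Suppose that a finite complex measure on $\R$ vanishes on intervals
$(\alpha_n,\beta_n)$ with $0<\alpha_1<\beta_1<\alpha_2<\cdots$ and
$\sum((\beta_n-\alpha_n)/\alpha_n)^2=\infty$. If its Fourier transform vanishes on
an interval, then the measure is zero.

Fix a positive function $\psi_0\in\Sc(\R)$ with spectrum in $[-1,1]$.

\begin{lem}\label{Beurling}
If $G\in\Sc'(\R)$ has spectrum in a thin set $Y$ and vanishes on an open interval,
then $G=0$.
\end{lem}
\begin{proof}
Let $\phi\in C_0^\infty(\R)$ be supported close to $0$. The Schwartz function
$v=\psi_0\cdot(G*\phi)$ vanishes on an interval. Its spectrum lies in $Y+[-1,1]$,
which misses an interval of length $\nu4^n/2$ in $[4^n,2\cdot4^n]$ for every large
$n$. Beurling's theorem gives $v=0$. Now let $\phi$ tend to the Dirac mass.
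\end{proof}

\begin{prop}\label{UC}
Fix $N\ge0$ and $\chi,\chi'\in C_0^\infty(\R)$ with $\chi'\not\equiv0$. Let $H$ have
spectrum in a thin set, with $\la x\ra^{-N/2}H\in L^2$. Then for $0<\eta\le1$, and
for $x_0$ in a bounded set,
\begin{align}
\|\chi H\|_{L^2}&\le\eta\|\la x\ra^{-N/2}H\|_{L^2}+C_\eta\|\chi'H\|_{L^2},
\label{UC1}\\
\|\chi((x-x_0)/\eta)H\|_{L^2}^2&\le C\eta^{1-\delta}\|\la x\ra^{-N/2}H\|_{L^2}^2.
\label{UC2}
\end{align}
\end{prop}
\begin{proof}
Write $\|\cdot\|_{(\sigma)}$ for the Sobolev norm of order $\sigma$. We first claim that
\begin{equation}\label{weakUC}
\|\chi H\|_{(-2)}\le\eta\|\la x\ra^{-N/2}H\|_{(-1)}+C_\eta\|\chi'H\|_{(-2)}.
\end{equation}
If not, there are $H_n$ with spectra in thin sets $Y_n$ such that
\[
\|\chi H_n\|_{(-2)}=1,\qquad \|\la x\ra^{-N/2}H_n\|_{(-1)}\le1/\eta,\qquad
\|\chi'H_n\|_{(-2)}\to0.
\]
Along a subsequence, $H_n\to H$ in $\Sc'$, and $Y_n$ converges locally to a thin set
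$Y$, possibly empty. The spectrum of $H$ lies in $Y$ and $\chi'H=0$, so $H=0$ by
Lemma \ref{Beurling}. But Rellich's theorem gives $\|\chi H\|_{(-2)}=1$. This proves
\eqref{weakUC}.

Translates of thin sets are thin, so \eqref{weakUC} applies to $e^{-ijx}H$ for every
$j\in\Z$. For $\sigma=1,2$ we have $\sum_j\la\xi-j\ra^{-2\sigma}\asymp1$, and hence
\[
\sum_{j\in\Z}\|e^{-ijx}v\|_{(-\sigma)}^2\asymp\|v\|_{L^2}^2.
\]
Taking $\ell^2$ norms in $j$ and adjusting $\eta$ gives \eqref{UC1}.

For \eqref{UC2} it suffices to estimate $v=\psi_0H$. Its spectrum lies in
$Y'=Y+[-1,1]$, which meets each interval of length $1/\eta$ in measure at most
$C\eta^{-\delta}$. Schur's test on the Fourier side gives
\[
\int|\chi((x-x_0)/\eta)v|^2dx
\le C\|v\|_{L^2}^2\,\sup_\xi\int_{Y'}\eta\la\eta(\xi-\xi')\ra^{-2}d\xi'
\le C\eta^{1-\delta}\|v\|_{L^2}^2.\qedhere
\]
\end{proof}

We need a phase space version of these inequalities. Let $g$ range over a compact
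family of normalized complex Gaussians, and put
$\cT G(\zeta)=(2\pi)^{-1/2}\la G,\tau_\zeta g\ra$.

\begin{lem}\label{model}
Fix $N\ge0$ and $L\ge1$. For $0<\eta\le1$ there are $C_\eta,R_\eta$ such that the
following holds for $R\ge R_\eta$. Let $G$ have spectrum in a thin set, with
\[
\cN=\int\la\zeta/R\ra^{-N}|\cT G|^2d\zeta<\infty.
\]
Let $I=[-LR,LR]$ and let $J\subset I$ be an interval. Then
\begin{align}
\int_{I\times I}|\cT G|^2&\le\eta\cN+C_\eta\int_{J\times2I}|\cT G|^2
&&\text{if }|J|\ge R/L,\label{model1}\\
\int_{J\times I}|\cT G|^2&\le C\eta^{1-\delta}\cN
&&\text{if }|J|\le\eta R,\label{model2}
\end{align}
where $C$ does not depend on $\eta$.
\end{lem}
\begin{proof}
Take $\chi_2\in C_0^\infty((-2L,2L);[0,1])$ equal to $1$ on $[-L,L]$. The function
\[
H(x)=R^{1/2}\big(\chi_2(D/R)G\big)(Rx)
\]
again has spectrum in a thin set. Let $\chi_1$ be either a test function or
$\la x\ra^{-N/2}$, and put $\chi(x,\xi)=\chi_1(x)\chi_2(\xi)$. By Taylor's formula,
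the kernel of
\[
\cT\chi_1(x/R)\chi_2(D/R)\cT^*-\chi(\cdot/R)\cT\cT^*
\]
at $(\zeta',\zeta)$ is $O(R^{-1}\la\zeta/R\ra^{-N/2}\la\zeta-\zeta'\ra^{-\infty})$.
Since $G=\cT^*\cT G$, Schur's test gives
\begin{equation}\label{antiWick}
\|\chi_1H\|_{L^2}=\|\chi(\cdot/R)\cT G\|_{L^2}+O(R^{-1}\cN^{1/2}).
\end{equation}
In particular $\|\la x\ra^{-N/2}H\|_{L^2}^2\le C\cN$.

To obtain \eqref{model1}, apply \eqref{UC1} with a first cutoff equal to $1$ on
$[-L,L]$ and a second cutoff supported in $J/R$. The second one can be chosen from a
fixed finite family. Then rewrite each term using \eqref{antiWick}. To obtain
\eqref{model2}, do the same with \eqref{UC2}. In both cases the errors are absorbed
for $R\ge R_\eta$.
\end{proof}

\subsection{Conservation of Flux}

We now assume \eqref{hyp}, and pass to a subsequence along which $m\to\mu$. Let
\[
\U'=\{d_-<r_0,\ d_+<r_0\},\qquad \U=\{d_-<r_1,\ d_+<r_1\}.
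\]
We take $r_0$ so small that \eqref{expand}, \eqref{distortion}, and \eqref{hyp} hold
near $\overline{\U'}\cup\kappa(\overline{\U'})$. We then take $r_1<r_0$ so small that
$\kappa^{\pm1}(\overline\U)\subset\U'$.

For $\rho\in\U'$ let $n(\rho)\le\infty$ be the first $n$ with
$\kappa^n(\rho)\notin\U'$. For finite $n\le n(\rho)$ put
\[
a_n=\prod_{0\le j<n}a\circ\kappa^j,\qquad
D_n=\left|\frac{\partial(s_-\circ\kappa^n)}{\partial s_-}\right|.
\]
For $0<r\le1$, let $n_r(\rho)$ be the first $n$ at which either $n=n(\rho)$ or
$D_n(\rho)\ge1/r$. Our basic weight is
\[
A_r(\rho)=a_{n_r(\rho)}(\rho).
\]

\begin{lem}\label{weights}
There is an $N_0$ such that the following hold uniformly for $0<r\le r'\le1$.
\begin{enumerate}
\item $1\le A_{r'}\le A_r\le Cr^{-N_0}$. For each $c>0$, we have
$A_r(\rho)\asymp a_{n(\rho)}(\rho)$ on $\{d_-\ge cr\}$.
\item $A_r\circ\kappa\asymp A_r$ on $\U$.
\item $A_r(\rho')\le C\la(\rho-\rho')/r\ra^{N_0}A_r(\rho)$ for $\rho,\rho'\in\U'$.
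\end{enumerate}
\end{lem}
\begin{proof}
The ratios $D_{n+1}/D_n$ lie in $[\lambda,C]$. An orbit leaves $\U'$ exactly when
$d_-$ reaches $r_0$, so \eqref{distortion} gives
\begin{equation}\label{stop}
D_{n_r(\rho)}(\rho)\asymp(d_-(\rho)+r)^{-1}.
\end{equation}
Together with $1\le a\le C$, this proves (1) and (2).

In (3) we may assume, by (1), that $|\rho-\rho'|$ is small. Follow both orbits up to
the first time $n$ at which $n=n_r(\rho)$, or $n=n_r(\rho')$, or their distance
exceeds a small fixed constant. Up to that time the difference in $s_-$ grows
geometrically and the difference in $s_+$ decays geometrically. The sum of the
distances is therefore bounded, and so is the sum of their $\beta$th powers. It
follows that $a_n(\rho)\asymp a_n(\rho')$ and $D_n(\rho)\asymp D_n(\rho')$. In each of
the three cases,
\[
D_n(\rho)\ge c\,(d_-(\rho)+r+|\rho-\rho'|)^{-1}.
\]
By \eqref{stop}, both $n_r(\rho)-n$ and $n_r(\rho')-n$ are at most
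$C+C\log\la(\rho-\rho')/r\ra$. This proves (3).
\end{proof}

The next lemma describes one step of the dynamics, with errors measured against a
weight.

\begin{lem}\label{onestep}
Let $0<w\le h^{-C}$ on $\U'$. Suppose that
$w(\rho')\le\Omega(|\rho-\rho'|/\eps)w(\rho)$, where $\Omega$ is increasing and of
polynomial growth, and that $w\circ\kappa\le Cw$ on $\U$. Then
\begin{equation}\label{step1}
\int_\U w\,dm\le\Big(\int k(\zeta)\Omega(|\zeta|)^{1/2}d\zeta\Big)^2
\int_\U w\circ\kappa\,dm+\Ohi.
\end{equation}
If $g$ is Lipschitz, is supported in a fixed compact subset of $\U$, and satisfies
$|g|+|\nabla g|\le w$, then
\begin{equation}\label{step2}
\Big|\int_\U\big(g-a\cdot g\circ\kappa\big)\,dm\Big|\le C\eps\int_\U w\,dm+\Ohi.
\end{equation}
\end{lem}
\begin{proof}
Put $U=T_hu$ and $U'=1_\U U$. By \eqref{expand} we have
$\kappa^{-1}(\overline\U)\cap\Gamma_+\subset\U$. Hence $U=U'+\Ohi$ near
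$\kappa^{-1}(\overline\U)$, by \eqref{hyp}. On $\U$ we therefore have
\[
U=\bM U+\Ohi=\bM U'+\Ohi.
\]
Since $\kappa$ preserves area, \eqref{step1} follows from \eqref{kernels} and Schur's
test.

For \eqref{step2}, we work modulo $\Ohi$ and start from $\int g\,dm=\la g\bM U',U\ra$.
The operator $g\bM-\bM\,(g\circ\kappa)$ has kernel
$(g(\rho')-g(\kappa\rho))\bM(\rho',\rho)$. This is negligible for $\rho'\notin\U$, and
for $\rho,\rho'\in\U$ we have
\[
|g(\rho')-g(\kappa\rho)|\le|\rho'-\kappa\rho|\,
\Omega(|\rho'-\kappa\rho|/\eps)\,w(\kappa\rho).
\]
By Schur's test, replacing $g\bM$ by $\bM\,(g\circ\kappa)$ costs
$O(\eps)\int_\U w\,dm$. The function $\bM((g\circ\kappa)U')$ is negligible outside
$\U$, so
\[
\la\bM((g\circ\kappa)U'),U\ra=\la\bM((g\circ\kappa)U'),\bM U\ra
=\la(g\circ\kappa)U',\bM^*\bM U\ra.
\]
Only the values of $U$ near $\kappa^{-1}(\overline\U)$ matter in the last expression,
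and there $U=U'$. We also have $T_hT_h^*U=U$. By the second bound in \eqref{kernels},
replacing $\bM^*\bM U$ by $aU$ costs another $O(\eps)\int_\U w\,dm$.
\end{proof}

A \emph{bump} will mean a Lipschitz function $0\le b\le1$ of the variable $s_-$ alone,
with compact support in $\{0<\dist(\cdot,C_-)<r_1\}$. We transport it backward by
setting
\[
f_b(\rho)=\sum_{0\le n<n(\rho)}a_n(\rho)\,b(\kappa^n\rho),\qquad\rho\in\U'.
\]
Then $f_b=b+a\cdot f_b\circ\kappa$ on $\U$, and $f_b=0$ on $\Gamma_-$. Off $\Gamma_-$,
each nonzero term has $n=n(\rho)+O(1)$ and $D_n\asymp1/d_-$. Since
$\|d\kappa^j\|\le CD_j$ and $\sum_{j\le n}D_j\le CD_n$, we get
\begin{equation}\label{fbounds}
f_b(\rho)+d_-(\rho)|\nabla f_b(\rho)|\le C_b\,a_{n(\rho)}(\rho).
\end{equation}
The constant in the bound for $f_b$ itself depends only on $\dist(\supp b,C_-)$.

For a large integer $p$, to be fixed in Section \ref{ss:blowup}, define the escape
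weight
\[
w_r=A_r\,(1+d_+/r)^{2p}(1+d_-/r)^{-p}.
\]
We shall compare the three quantities
\[
Q_0(r)=\int_{\{d_\pm\le r\}}A_r\,dm,\qquad
Q_1(r)=\int_\U\frac{rA_r}{d_-+r}\,dm,\qquad
Q_2(r)=\int_\U w_r\,dm.
\]
We also write $\Sigma_r(L)=\U\cap\{r/L\le d_-\le Lr\}$.

\begin{lem}\label{flux}
There is an $L_0$, depending only on $\kappa$, with the following property. For each
bump $b$ and each $L\ge1$ there is a $C$ such that, for $\eps\le r\le1/C$,
\begin{align}
\int_{\Sigma_r(L)}f_b\,dm&\le C\int_\U b\,dm+C\frac\eps rQ_1(r)+\Ohi,\label{flux1}\\
\int_\U b\,dm&\le\int_{\Sigma_r(L_0)}f_b\,dm+C\frac\eps rQ_1(r)+\Ohi.\label{flux2}
\end{align}
\end{lem}
\begin{proof}
Let $\psi$ equal $0$ on $[0,1/L]$, equal $1$ on $[2L,\infty)$, and be linear in
between. Let $\theta\in C_0^\infty([0,r_1))$ equal $1$ near $0$. Put
\[
g=\theta(d_+)\,\psi(d_-/r)\,f_b.
\]
By \eqref{fbounds} and Lemma \ref{weights}, the estimate \eqref{step2} applies with
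$w=CA_r/(d_-+r)$, uniformly for $r\ge\eps$. Its right-hand side is
$C(\eps/r)Q_1(r)+\Ohi$.

The factors $\theta$ may be dropped from the integral, because
$\WF_h(u)\subset\Gamma_+$. For small $r$ what remains is
\[
g-a\cdot g\circ\kappa=b-\varphi f_b,\qquad
\varphi=\psi(d_-\circ\kappa/r)-\psi(d_-/r).
\]
By \eqref{expand} we have $0\le\varphi\le1$, and $\varphi\ge c>0$ on $\Sigma_r(L)$.
This gives \eqref{flux1}. For $L=1$, the function $\varphi$ vanishes outside
$\Sigma_r(L_0)$ for a suitable $L_0$. This gives \eqref{flux2}.
\end{proof}

\begin{lem}\label{core}
For every sufficiently large $p$ there is a $C$ such that, for $C\eps\le r\le1/C$ and
small $h$,
\[
Q_2(r)\le CQ_0(r)+\Ohi,\qquad Q_1(r)\le C(Q_0(r)+1).
\]
\end{lem}
\begin{proof}
Apply \eqref{step1} to $w_r$, with
\[
\Omega(t)=C\la\eps t/r\ra^{N_0}(1+C\eps t/r)^{3p}.
\]
By dominated convergence, the constant in \eqref{step1} is at most some $C_*$
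independent of $p$, provided that $r/\eps$ is large depending on $p$. By
\eqref{expand} and Lemma \ref{weights},
\[
\frac{w_r\circ\kappa}{w_r}\le
C\left(\frac{1+d_+/(\lambda r)}{1+d_+/r}\right)^{2p}
\left(\frac{1+d_-/r}{1+\lambda d_-/r}\right)^{p}.
\]
Both fractions on the right are at most $1$. Outside $\{d_\pm\le r\}$, one of them is
at most a fixed number less than $1$. For large $p$ the ratio is thus at most
$1/(2C_*)$ there. Hence $Q_2\le\frac12Q_2+CQ_0+\Ohi$, which is the first claim.

For the second claim, choose a bump $b_0$ equal to $1$ on $\{r_2\le d_-\le Cr_2\}$,
where $C$ is the constant of \eqref{expand} and $r_2$ is small. Every orbit that starts
in $\{0<d_-\le r_2\}$ visits this set, so $f_{b_0}\ge c\,a_{n(\rho)}$ at its starting
point. By Lemma \ref{weights}(1), the function $Q_1(r)/r$ is nonincreasing. Thus
\eqref{flux1} gives, for $r\le r'\le1/C$,
\[
\int_{\Sigma_{r'}(2)}A_r\,dm\le C+C\frac\eps{r'}Q_1(r')\le C+C\frac\eps rQ_1(r).
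\]
Where $d_-$ is bounded below, $A_r$ is bounded. Summing over $r'=2^jr$ with weights
$2^{-j}$, and bounding the region $d_-\le r$ by $Q_2$, we obtain
\[
Q_1(r)\le CQ_2(r)+C+C\frac\eps rQ_1(r).
\]
The last term is absorbed when $r/\eps$ is large.
\end{proof}

\subsection{Blowing Up at the Planck Scale}\label{ss:blowup}

From now on $r=R\eps$, where $R$ is large and stays fixed as $h\to0$. Put
$N=p+N_0+3$. For $q\in K$ define
\begin{gather*}
B_q(L)=\{\rho:\ |s_\pm(\rho)-s_\pm(q)|\le Lr\},\qquad
m_q=\int_\U\la(\rho-q)/r\ra^{-N}dm(\rho),\\
Z_q=\frac1{A_r(q)}\Big(h^2+\sum_{n\ge0}\Theta^{-n}
\int_\U\la(\rho-\kappa^{-n}q)/r\ra^{-3}w_r(\rho)\,dm(\rho)\Big).
\end{gather*}
The constant $\Theta$ is chosen as follows. Let $K_r$ be a maximal $r$-separated subset
of $K$, so that $|K_r|\le C/h$. The set $\kappa^{-n}(K_r)$ is $C^{-n}r$-separated, and
therefore
\[
\sum_{q\in K_r}\la(\rho-\kappa^{-n}q)/r\ra^{-3}\le C^{2n+1}.
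\]
We fix $\Theta>C^2$, which depends only on $\kappa$. Using this bound and Lemma
\ref{weights}(3), we get
\begin{equation}\label{sums}
\sum_{q\in K_r}A_r(q)\,m_q\le CQ_2(r),\qquad
\sum_{q\in K_r}A_r(q)\,Z_q\le CQ_2(r)+Ch.
\end{equation}

We now transfer Lemma \ref{model} to the state $u$.

\begin{prop}\label{blowup}
Let $p$ be sufficiently large. For each $L\ge1$ there is an $L'$, and for each
$0<\eta\le1$ there are $C_\eta,R_\eta$, such that the following holds for fixed
$R\ge R_\eta$. As $h\to0$, uniformly in $q\in K$ and in intervals
$J\subset s_-(q)+[-Lr,Lr]$,
\begin{align}
m(B_q(L))&\le\eta m_q+C_\eta\,m(B_q(L')\cap\{s_-\in J\})+o(1)Z_q
&&\text{if }|J|\ge r/L,\label{local1}\\
m(B_q(L)\cap\{s_-\in J\})&\le L'\eta^{1-\delta}m_q+o(1)Z_q
&&\text{if }|J|\le\eta r.\label{local2}
\end{align}
\end{prop}
\begin{proof}
Take any sequence $h\to0$, with points $q=q(h)$ and intervals $J=J(h)$. We pass to
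subsequences freely. We first construct a limit of $u$ near $q$, and then show that it
has thin spectrum.

Assume $q\to q_0$, and put $q_n=\kappa^{-n}q_0$. Consider
\[
F_n^h=Z_q^{-1/2}\,W_{\kappa^{-n}q}^*u.
\]
By \eqref{rescale}, Lemma \ref{weights}, and the definition of $Z_q$,
\begin{equation}\label{apriori}
\int\la\zeta/R\ra^{-N_0-3}\frac{(1+d_+/r)^{2p}}{(1+d_-/r)^p}\,|T_1F_n^h|^2d\zeta
\le C_1^{n+1}.
\end{equation}
Here $d_\pm$ are evaluated at $\kappa^{-n}q+\eps\zeta$, the integral is over those
$\zeta$ for which this point lies in $\U$, and $C_1$ does not depend on $p$. The
remaining $\zeta$ have $|\zeta|\ge c/\eps$. For them $|T_1F_n^h|\le CZ_q^{-1/2}$, which
is bounded by a fixed power of $|\zeta|$. Hence for each $n$ the family $F_n^h$ is
bounded in $\Sc'$.

By a diagonal argument, $F_n^h\to F_n$ in $\Sc'$ for every $n$, and then
$T_1F_n^h\to T_1F_n$ locally uniformly. Since $Z_q$ is bounded below by a power of $h$,
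\eqref{hyp} and \eqref{propagation} give in the limit
\[
F_{n-1}=c_n\,\wh{d\kappa(q_n)}F_n,\qquad|c_n|\le C.
\]

Choose linear symplectic maps $P_n$ such that $ds_-(q_n)\circ P_n=x$ and
$ds_+(q_n)\circ P_n=j_n\xi$. They lie in a compact set, and $|j_n|\asymp1$. Put
$G_n=\wh P_n^{-1}F_n$. Then $|T_1F_n(P_n\zeta)|=|\cT_nG_n(\zeta)|$, where $\cT_n$ is
the transform of Section \ref{ss:prelim} with $g=\wh P_n^{-1}g_0$. In these coordinates
$d\kappa^n(q_n)$ is the map $(x,\xi)\mapsto(\Lambda_nx,\xi/\Lambda_n)$, with
$|\Lambda_n|\ge\lambda^n$. Thus for $\phi\in\Sc$,
\begin{equation}\label{dilate}
|\la G_0,\phi\ra|\le C^n|\la G_n,\phi_n\ra|,\qquad
\phi_n(x)=|\Lambda_n|^{1/2}\phi(\Lambda_nx).
\end{equation}

We may assume that the sets $(C_+-s_+(q))/(j_0\eps)$ converge locally to a thin set $Y$.
The coordinates are $C^1$ and $\Gamma_+$ is invariant near $K$. So at the point
$\kappa^{-n}q+\eps P_n(x,\xi)$ we have
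\[
d_+/\eps\to|j_n|\dist(\xi,\Lambda_nY),\qquad d_-/\eps\le|x|+o(1).
\]
Fatou's lemma turns \eqref{apriori} into
\begin{equation}\label{limitbound}
\int\la\zeta\ra^{-N_0-3}\la x\ra^{-p}\la\dist(\xi,\Lambda_nY)\ra^{2p}
|\cT_nG_n|^2d\zeta\le C_{p,R}\,C_1^n.
\end{equation}

We claim that the spectrum of $G_0$ lies in $Y$. Let
$\wh\phi\in C_0^\infty(\R\setminus Y)$. The derivatives of $\wh{\phi_n}$ are bounded
uniformly in $n$, so integration by parts gives, for every $l$,
\[
|\cT_n\phi_n(x,\xi)|\le C_l\la x\ra^{-l}\la\dist(\xi,\Lambda_n\supp\wh\phi)\ra^{-l}.
\]
The set $\Lambda_n\supp\wh\phi$ lies in $\{|\xi|\le C|\Lambda_n|\}$, and its distance
from $\Lambda_nY$ is at least $c|\Lambda_n|$. It follows that
\[
\int\la\zeta\ra^{N_0+3}\la x\ra^{p}\la\dist(\xi,\Lambda_nY)\ra^{-2p}
|\cT_n\phi_n|^2d\zeta\le C_{p,\phi}|\Lambda_n|^{N_0+4-2p}.
\]
Combining this with \eqref{dilate}, \eqref{limitbound}, and the Cauchy--Schwarz
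inequality, we find
\[
|\la G_0,\phi\ra|^2\le C_{p,R,\phi}\,\big(C_2\lambda^{N_0+4-2p}\big)^n,
\]
where $C_2$ depends only on $\kappa$ and the bounds on $a$. We fix $p$ so that Lemma
\ref{core} applies and $C_2\lambda^{N_0+4-2p}<1$. Letting $n\to\infty$ proves the claim.

Finally, suppose that along our sequence \eqref{local1} or \eqref{local2} fails with
$o(1)$ replaced by a fixed $c>0$. Divide by $Z_q$ and use the variable $\zeta$ given by
$\rho=q+\eps P_0\zeta$. The measure $m/Z_q$ converges to $|\cT_0G_0|^2d\zeta$, with
local uniform convergence of densities. The box $B_q(L)$ converges to
$\{|x|\le LR,\ |j_0\xi|\le LR\}$, and we may assume that $(J-s_-(q))/\eps$ converges.
The masses of the boxes and strips therefore converge. By Fatou's lemma, the quantity
$\cN$ for $G_0$ is at most $C\liminf m_q/Z_q$, and the assumed failure makes this
finite. With suitable $L'$, $C_\eta$, $R_\eta$, the limiting inequality contradicts
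Lemma \ref{model}, applied with a fixed multiple of $L$, and in the case of
\eqref{local1} with $\eta/C$ in place of $\eta$.
\end{proof}

\subsection{Comparing Masses on the Outgoing Tail}

Summing the local inequalities shows that the flux through any one bump controls all
the mass at the Planck scale.

\begin{prop}\label{key}
For each bump $b\not\equiv0$ there are $C_b,R_b$ such that, for $R\ge R_b$,
\[
\limsup_{h\to0}Q_0(R\eps)\le C_b\Big(\int_\U b\,d\mu+\frac1R\Big).
\]
\end{prop}
\begin{proof}
Choose a compact interval on which $b\ge c>0$. For $q\in K_r$ let $J_q$ be its image
under the branch given by Proposition \ref{holes}, with $y=s_-(q)$. Enlarge $L$ so that
the boxes $B_q(L)$, $q\in K_r$, cover $\{d_\pm\le r\}$.

The set $B_q(L')\cap\{s_-\in J_q\}$ lies in $\Sigma_r(L)$. The orbit of each of its
points reaches $\{b\ge c\}$ a bounded time before leaving $\U'$. So
$f_b\ge c'A_r(q)$ on this set, by Lemma \ref{weights}. The boxes $B_q(L')$ have bounded
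overlap. Multiply \eqref{local1} by $A_r(q)$, sum over $K_r$, and use \eqref{sums}.
This gives
\[
Q_0\le C\eta Q_2+C_\eta\int_{\Sigma_r(L)}f_b\,dm+o(1)(Q_2+1),
\]
with $C$ independent of $\eta$ and $R$. By \eqref{flux1} and Lemma \ref{core},
\[
Q_0\le C\eta Q_0+C_\eta\Big(\int_\U b\,dm+\frac{Q_0+1}R\Big)+o(1)(Q_0+1).
\]
Choose first $\eta$ small, then $R$ large, and then $h$ small. The terms containing
$Q_0$ on the right are absorbed. Finally $\int_\U b\,dm\to\int_\U b\,d\mu$, because
$\partial\U\cap\supp b$ does not meet $\Gamma_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainR}]
Let $b\not\equiv0$ and $b'$ be bumps. On $\Sigma_r(L_0)$ we have
$f_{b'}\le CA_r\le C'w_r$. Hence \eqref{flux2} and Lemma \ref{core} give
\[
\int_\U b'\,dm\le CQ_0(r)+C/R+\Ohi.
\]
Let $h\to0$, apply Proposition \ref{key}, and then let $R\to\infty$. We obtain
\begin{equation}\label{harnack}
\int_\U b'\,d\mu\le C_{b,b'}\int_\U b\,d\mu.
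\end{equation}

We prove part (1). By \eqref{hyp}, $\U\cap\supp\mu\subset\Gamma_+$. Suppose that some
$\rho_0\in\U\cap\Gamma_+$ lies outside $\supp\mu$. Applying \eqref{step2} to a fixed
$g\ge0$ gives $\int g\,d\mu\ge\int_\U g\circ\kappa\,d\mu$. Consequently, if
$\rho,\kappa\rho\in\U$ and $\kappa\rho\notin\supp\mu$, then $\rho\notin\supp\mu$.

The backward orbit of $\rho_0$ stays in $\U\cap\Gamma_+$, and $\kappa^n$ contracts the
segment $\{s_-=s_-(\kappa^{-n}\rho_0)\}$ by at least $\lambda^{n}$. Take $n$ large, and
let $J$ be a small open interval around $s_-(\kappa^{-n}\rho_0)$. Then $\kappa^n$ maps
$\Gamma_+\cap\{s_-\in J\}$ into the complement of $\supp\mu$, and all intermediate
images lie in $\U$. It follows that $\mu(\U\cap\{s_-\in J\})=0$. As $C_-$ is nowhere
dense, there is a nonzero bump $b$ supported in $J$. By \eqref{harnack}, every bump then
has integral zero. Thus $\mu(\U\setminus\Gamma_-)=0$, and so $\mu(\U\setminus K)=0$.

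We prove part (2). Fix a compact subset of $\{0<\dist(\cdot,C_-)<r_1\}$. It suffices to
show that $\int_\U b\,d\mu\le C\eta^{1-\delta}$ for small $\eta$, whenever $b$ is a bump
supported in this compact set and in an interval of length $\eta$. Proposition
\ref{key}, applied to one fixed bump, and Lemma \ref{core} provide $R_*$ and $C$ such
that
\begin{equation}\label{bounded}
\limsup_{h\to0}\big(Q_1(R\eps)+Q_2(R\eps)\big)\le C\qquad\text{for all }R\ge R_*.
\end{equation}

We estimate the right-hand side of \eqref{flux2}. On $\Sigma_r(L_0)$ we have
$f_b\le CA_r$, with $C$ independent of $\eta$. On the part where $d_+>r$, Lemma
\ref{weights}(1) gives
\[
w_{R_*\eps}\ge c(R/R_*)^pA_r.
\]
That part therefore contributes at most $C(R_*/R)^pQ_2(R_*\eps)$.

The part where $d_+\le r$ is covered by the boxes $B_q(L)$, $q\in K_r$, with $L$ fixed.
If $f_b(\rho)\ne0$ there, then $s_-(\rho)\in\Phi(\supp b)$ for a branch $\Phi$ with
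$|\Phi'|\asymp r$. The images of such branches have length $\asymp r$ and bounded
overlap, so only boundedly many meet $s_-(q)+[-Lr,Lr]$. In each box, $s_-$ is thus
confined to boundedly many intervals of length $C\eta r$. By \eqref{local2} and
\eqref{sums}, this part contributes at most $C\eta^{1-\delta}Q_2(r)+o(1)(Q_2(r)+1)$.

Letting $h\to0$ and using \eqref{bounded}, we conclude that for all large $R$,
\[
\int_\U b\,d\mu\le C\eta^{1-\delta}+C(R_*/R)^p+C_b/R.
\]
It remains to let $R\to\infty$.
\end{proof}

\section{Open Quantum Maps on the Torus}\label{s:torus}

In this section $N$ is an even integer and $h=1/(2\pi N)$. The state space $H_N$
consists of the distributions on $\R$ that are invariant under the quantized
translations by $\Z^2$. It has dimension $N$, and the combs
$N^{-1/2}\sum_{j\in\Z}\delta_{j+n/N}$, $0\le n<N$, form an orthonormal basis. The
operators $\Op_N\chi$ and $\wh S_N$ are the restrictions to $H_N$ of the Weyl
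quantization $\Op_h\chi$ and of the semiclassical metaplectic operator of $S$.

To pass to the line we use an identity of Borns-Weil
\cite[Proposition 3.2 and Corollary 3.4]{BW}. If $\psi\in C_0^\infty(\R^2;\R)$ and
$u\in H_N$, then
\begin{equation}\label{sampling}
\|(\Op_h\psi)u\|_{L^2(\R)}^2=\la(\Op_N\sigma)u,u\ra_{H_N},
\end{equation}
where $\sigma$ is the $\Z^2$-periodization of the Moyal product $\psi\#\psi$.

\begin{proof}[Proof of Theorem \ref{mainT}]
Let $(\Op_N\chi)\wh S_Nu=zu$ with $|z|^2\to\Lambda\in(0,1)$. Iterating this equation
shows that $\WF_h(u)\subset\bigcap_{n\ge0}S^n(\supp\chi)$. Near $K$ this set is the
union of the local unstable manifolds. Egorov's theorem gives
\begin{equation}\label{eigenmeasure}
\Lambda\mu=\chi^2S_*\mu.
\end{equation}
Hence $\mu(K)=0$, and the probability measure $\mu$ is carried by the set
\[
\Gamma_+^\circ=\{\rho:\ \chi(S^{-n}\rho)>0\text{ for all }n\ge0\}.
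\]

Since $K$ is totally disconnected, it can be covered by finitely many small open sets
with disjoint closures. Lift each of them to $\R^2$. On a neighborhood of the lifted
copy of $K$, the map $S$ induces a symplectomorphism $\kappa$, which is locally $S$
followed by an integer translation. Let $\psi$ equal $1$ near that copy, and put
$v=(\Op_h\psi)u$. By \eqref{sampling}, $v$ is bounded in $L^2(\R)$, and near the lifted
copy it has the same wavefront set and semiclassical measure as $u$. Integer
translations fix $u$. Thus $v=Mv$ microlocally there, where $M$ is a Fourier integral
operator associated with $\kappa$ and $a=|z|^{-2}$. Theorem \ref{mainR} applies to a
constant multiple of $v$.

The backward orbit of any point of $\Gamma_+^\circ$ converges to $K$, and so eventually
lies in $\U\cap\Gamma_+$. By \eqref{eigenmeasure}, the alternative
$\mu(\U\setminus K)=0$ would force $\mu=0$. Therefore $\supp\mu$ contains
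$\U\cap\Gamma_+$. By part (2) of Theorem \ref{mainR} and $\mu(K)=0$, there are no atoms
in $\U$. Equation \eqref{eigenmeasure} carries both statements to all of
$\Gamma_+^\circ$.
\end{proof}

\section{Resonant States on Surfaces}\label{s:surfaces}

\subsection{Review of Resonant States}

A resonant state is a nonzero solution of $(P-z)u=0$ in the range of the residue at $z$
of the meromorphically continued resolvent. Let $\varphi^t$ be the Hamiltonian flow of
$|\xi|^2+V$. In case (a) this means the billiard flow, with incident and reflected
covectors identified. Consider a sequence of states as in Theorem \ref{mainX}, with
$\gamma_h=-2\im z/h\to\gamma$. We use two known facts.

The first is a consequence of the outgoing condition and propagation of singularities.
The states are bounded in $L^2_{\mathrm{loc}}$ and satisfy $\WF_h(u)\subset\Gamma_+$.
Each semiclassical measure is a nonzero Radon measure on $\Gamma_+$, and for Borel sets
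$B$,
\begin{equation}\label{scaling}
\mu(\varphi^t(B))=e^{\gamma t}\mu(B).
\end{equation}
See \cite[Theorem 4]{NZ} and \cite[Chapter 6]{DZ} for Euclidean ends,
\cite[Chapter 5]{DZ} and \cite[\S4]{DZa} for funnels, and \cite{MS,Burq} for
propagation at an obstacle.

The second is the spectral gap: $\gamma>0$. This is due to Bourgain and Dyatlov
\cite{BD} for hyperbolic surfaces, to Vacossin \cite{Vacossin} in cases (a) and (c), and
to Tao \cite{Tao} in case (b). We use it only to deduce from \eqref{scaling} that
$\mu(K)=0$.

\subsection{Reduction to a Poincar\'e Section}

Since $K$ is topologically one-dimensional, there is a finite union $\Sigma$ of small
disjoint discs in the energy surface, transverse to the flow, which meets every trapped
trajectory and satisfies $\partial\Sigma\cap K=\emptyset$ (see \cite[\S2]{NSZ1}). In
case (a) the trapped rays meet the obstacles transversally, and we place the discs over
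the interior of $X$. The return map $\kappa$ and the return time $\tau>0$ are smooth
near $K\cap\Sigma$. After we embed the discs symplectically and disjointly in $\R^2$,
the set $K\cap\Sigma$ is a horseshoe of dimension $2\delta$. Near it,
$\Gamma_+\cap\Sigma$ is the union of its local unstable manifolds.

We recall the quantum monodromy construction of \cite{SZm} and \cite[\S4]{NSZ1}. Near
each disc, a microlocally unitary Fourier integral operator conjugates $P-E$ to $hD_t$
on $\R_t\times\R_y$, with the disc lying over $t=0$. Microlocally, the state $u$ becomes
\begin{equation}\label{flowbox}
e^{i(z-E)t/h}v(y),
\end{equation}
where $v$ is bounded in $L^2(\R)$. We add up the functions $v$ from the different discs,
after cutting them off to their disjoint regions of phase space.

Solving $(P-z)u=0$ microlocally from one disc to the next gives $v=Mv$ near
$K\cap\Sigma$. Here $M$ is a Fourier integral operator of order zero associated with
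$\kappa$. In case (a), each transversal reflection is crossed using the geometric optics
parametrix (see G\'erard \cite{Gerard}). For real $z$ the operator $M$ is microlocally
unitary, by conservation of flux. In general the transport equation multiplies its
principal symbol by $e^{i(z-E)\tau/h}$. Hence
\[
a=e^{\gamma_h\tau}\ge1.
\]

\begin{proof}[Proof of Theorem \ref{mainX}]
By the preceding discussion, a constant multiple of $v$ satisfies \eqref{hyp}. By
\eqref{flowbox}, in a flow box we have $\mu=e^{\gamma t}dt\otimes\mu_\Sigma$, where
$\mu_\Sigma$ is the semiclassical measure of $v$. Let $\U\subset\Sigma$ be the
neighborhood given by Theorem \ref{mainR}.

Every backward trajectory in $\Gamma_+$ converges to $K$, and so passes through
$\U\cap\Gamma_+$. Since $\mu\ne0$ and $\mu(K)=0$, it follows from \eqref{scaling} that
$\mu_\Sigma(\U\setminus K)>0$. Theorem \ref{mainR} now gives
$\U\cap\Gamma_+\subset\supp\mu_\Sigma$. The support of $\mu$ is invariant under the flow
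by \eqref{scaling}, so it equals $\Gamma_+$. This proves (1).

For $\rho$ as in (2), the backward flow is a diffeomorphism from a neighborhood of
$\rho$ into a flow box over $\U\setminus K$. The estimate follows from Theorem
\ref{mainR}(2) and \eqref{scaling}, with one more factor of $\eta$ coming from the flow
direction.

If the inequality in (3) failed, there would be normalized resonant states with
$h\to0$ and $\|u\|_{L^2(\Omega)}\to0$. A subsequence would have a semiclassical measure
vanishing on $\pi^{-1}(\Omega)$, contrary to (1). Finally, in case (b) every point of
the universal cover is joined by a geodesic ray to a point of the limit set. This ray
stays within a bounded distance of the convex hull of the limit set, so its projection
to $X$ is bounded. Hence $\pi(\Gamma_+)=X$.
\end{proof}

\end{document}
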